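\documentclass[11pt]{amsart}
\usepackage{amssymb,mathrsfs,hyperref}

\newcommand\CC{\mathbb{C}}
\newcommand\DD{\mathbb{D}}
\newcommand\PP{\mathbb{P}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\RR{\mathbb{R}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\cA{\mathcal{A}}
\newcommand\cE{\mathcal{E}}
\newcommand\cI{\mathcal{I}}
\newcommand\cL{\mathcal{L}}
\newcommand\cS{\mathcal{S}}
\newcommand\cT{\mathcal{T}}
\newcommand\cX{\mathcal{X}}
\newcommand\eps{\varepsilon}
\newcommand\la{\lambda}
\newcommand\ch{\operatorname{ch}}
\newcommand\Diff{\operatorname{Diff}}
\newcommand\Ind{\operatorname{Ind}}
\newcommand\Top{\operatorname{Top}}
\newcommand\STop{\operatorname{STop}}
\newcommand\Or{\operatorname{O}}
\newcommand\SO{\operatorname{SO}}
\newcommand\SU{\operatorname{SU}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
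\newtheorem{ques}[thm]{Question}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Instanton sum rules and smoothing theory]
{$\SU(3)$-instanton sum rules and the failure of smoothing theory for the four-disc}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\xi$ be a smooth $D^4$-bundle over a sphere, trivialized along its boundary. We show that the topological Pontryagin numbers which smoothing theory attaches to $\xi$ are zero. It follows that Morlet's theorem is false in dimension four, even rationally. The proof adapts the cobordism argument behind the superconformal sum rules, with $\SU(3)$ instantons in place of $\SO(3)$ monopoles, and needs no gluing hypothesis.
\end{abstract}
\maketitle

\section{Introduction}

We write $\Diff_\partial(D^d)$ for the group of diffeomorphisms of the $d$-disc that are the identity near the boundary, and $\Top(d)$ for the group of homeomorphisms of $\RR^d$. A bundle with structure group $\Diff_\partial(D^d)$ is topologically trivial by the Alexander trick. Comparing its vertical tangent bundle with this trivialization defines the \emph{smoothing map},
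\begin{equation}\label{eq:Morlet}
B\Diff_\partial(D^d)\longrightarrow \Omega^d_0\bigl(\Top(d)/\Or(d)\bigr).
\end{equation}
Morlet's theorem \cite{BL,KS} says that \eqref{eq:Morlet} is a weak equivalence when $d\ne4$. In those dimensions, smooth disc bundles are therefore classified by tangential data.

\begin{ques}\label{ques:Morlet}
Is the smoothing map a weak equivalence, or at least a rational one, when $d=4$?
\end{ques}

The groups $\pi_jB\Or(4)$ are finite for $j\ge5$. For $k\geq 2$, the smoothing map thus gives a homomorphism
\[
\pi_{4k-5}B\Diff_\partial(D^4)\to\pi_{4k-1}\bigl(\Top(4)/\Or(4)\bigr)\otimes\QQ\cong\pi_{4k}B\Top(4)\otimes\QQ .
\]
Evaluating the $k$-th topological Pontryagin class on the image of $\xi$ defines its \emph{Pontryagin number}, $p_k(\xi)\in\QQ$. Our main result is

\begin{thm}\label{thm:Main}
For every $k\ge2$ and every $\xi\in\pi_{4k-5}B\Diff_\partial(D^4)$, one has $p_k(\xi)=0$.
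\end{thm}

Nothing of the kind holds for topological $\RR^4$-bundles. Together with a theorem of Galatius and Randal-Williams \cite{GRWPont}, Theorem \ref{thm:Main} answers Question \ref{ques:Morlet} in the negative.

\begin{cor}\label{cor:Morlet}
The map $\pi_3B\Diff_\partial(D^4)\otimes\QQ\to\pi_7(\Top(4)/\Or(4))\otimes\QQ$ is not surjective.
\end{cor}

The theorem also restricts the exotic spheres that come from dimension four. The Gromoll map sends $\pi_2\Diff_\partial(D^4)$ to the group $\Theta_7\cong\ZZ/28$ of homotopy seven-spheres. Its analogue on $\pi_1\Diff_\partial(D^5)$ is onto; see \cite[Appendix A]{CSS}.

\begin{cor}\label{cor:Gromoll}
Every element in the image of $\pi_2\Diff_\partial(D^4)\to\Theta_7$ has order dividing four.
\end{cor}

These results are unconditional. The only gluing theorem that we use is the classical collar theorem for a single $\SU(2)$ instanton.

\subsection{Background}
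Following Pidstrigach and Tyurin \cite{PT}, Feehan and Leness \cite{FL2a,FL2b,FL5} study a gauge theory by realizing its moduli space as a reducible locus in a larger one. The irreducible solutions of the larger theory form a cobordism between links of such loci. When only the Seiberg--Witten links contribute, the cobordism yields a vanishing theorem. This is how the superconformal sum rules of Mari\~no, Moore, and Peradze \cite{MMP} are derived in \cite{FKLM,FL8}, and Feehan and Leness show in \cite{FL7} that those rules and the $\SO(3)$-monopole cobordism formula imply Witten's conjecture. The sum rules are restrictions on smooth topology that the Seiberg--Witten equations alone do not reveal. Their derivation in \cite{FL8} rests on a gluing hypothesis, because irreducible solutions accumulate at reducibles in the lower levels of the Uhlenbeck compactification.

We take this mechanism, rather than Witten's conjecture itself, as our starting point. We apply it to the four-sphere, where the Donaldson and Seiberg--Witten invariants give no information. The larger theory is that of $\SU(3)$ instantons of charge one on the fibers of an $S^4$-bundle, and the reducible locus is the moduli space of $\SU(2)$ instantons. This locus reaches the Uhlenbeck boundary, but no irreducible solutions come near it there. The reason is an index count of the kind used in \cite{AHS} for the round sphere. Hence the link of the reducibles bounds, and we obtain two sum rules (Theorem \ref{thm:SumRules}). Our treatment of the link by a thickened moduli space and Segre classes follows \cite{FL2a,FL2b}.

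Weiss \cite{Weiss} discovered that topological Pontryagin classes do not obey the vanishing relations familiar from vector bundles. For large even $d$, the resulting classes detect the lowest non-zero rational homotopy groups of $B\Diff_\partial(D^d)$ \cite{KRW}. Theorem \ref{thm:Main} shows that all of them disappear when $d=4$. To recognize $p_k(\xi)$ in our sum rules we borrow Weiss's idea of combining the stable homology of diffeomorphism groups with the family signature theorem.

Watanabe \cite{Wat} proved that $B\Diff_\partial(D^4)$ is rationally non-trivial. Lin and Xie \cite{LX} showed that his invariants depend only on the formal smooth structure, so they do not decide Question \ref{ques:Morlet}. Gauge theory for families, which began with Ruberman \cite{Rub} and is surveyed in \cite{Konno}, has produced many differences between smooth and topological bundles whose fibers have $b_2>0$. The closest of these results to ours is Baraglia's computation of the tautological classes of definite four-manifolds \cite{Bar}. Those are primary classes, whereas $p_k(\xi)$ is secondary. We know of no earlier obstruction to the surjectivity of \eqref{eq:Morlet}.

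\subsection{Outline}
In Section \ref{sec:Prelim} we express $p_k(\xi)$ as the defect in an index formula, prove two linear estimates, and recall the collar theorem. Section \ref{sec:SumRules} contains the $\SU(3)$ cobordism. It shows that a relative Chern number of the $\SU(2)$ moduli space vanishes. In Section \ref{sec:Chern} we identify that number with a non-zero multiple of $p_k(\xi)$. We do so by completing the moduli space to a closed cycle of connections on a stabilized four-manifold, where the index theorem for families applies. The main results are deduced in Section \ref{sec:Proofs}.

\section{Preliminaries}\label{sec:Prelim}

Cohomology has rational coefficients, and $\pi_*$ denotes integration over the fiber. We fix $k\ge2$ and put $n=4k-5$, $\DD=D^{n+1}$, and $B=\partial\DD$. We also fix $\xi\in\pi_nB\Diff_\partial(D^4)$. Since $p_k$ is additive, we may replace $\xi$ by a non-zero multiple whenever convenient.

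\subsection{Sphere bundles and their stabilizations}\label{subsec:Bundles}
Choose disjoint closed discs $D_0,D_1,D_2\subset S^4$, and let $q_j$ be the center of $D_j$ for $j=1,2$. Let $E\to B$ be the $S^4$-bundle obtained by inserting $\xi$ in the interior of $D_0$. Give it a fiberwise metric which is independent of $b\in B$ outside a compact subset of that interior, and Euclidean near $D_1$ and $D_2$. The Alexander trick gives a fiberwise homeomorphism $E\cong S^4\times B$ supported in $D_0$. We use it throughout to identify these spaces topologically.

Consider the $4k$-cell $\mathbf e=D_0\times\DD$. As $\pi_{4k-1}B\Or(4)$ is finite, we may assume that the vertical tangent bundle of $E$ extends to a vector bundle $V$ over $S^4\times\DD$ which equals $TS^4$ outside $\mathbf e$. Over $\partial\mathbf e$, the bundle $V$ is identified with the vertical tangent microbundle $\tau$. Gluing $V|_{\mathbf e}$ to $\tau|_{\mathbf e}$ gives an $\RR^4$-bundle over $S^{4k}$. Up to a sign fixed by convention, its Pontryagin number is $p_k(\xi)$.

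Let $W_g=\#^g(S^2\times S^2)$, and let $W_{g,1}$ be the complement of an open disc in it.

\begin{thm}[Galatius and Randal-Williams]\label{thm:GRW}
\cite[Theorem 1.5]{GRWII}
The colimit over $g$ of $H_*(B\Diff_\partial(W_{g,1}))$ is $H_*(\Omega^\infty_0MT\mathrm{Spin}(4))$.
\end{thm}

The rational cohomology of this infinite loop space is polynomial on classes of degrees divisible by four. Since $n$ is odd, the image of $\xi$ in $H_n(B\Diff_\partial(W_{g,1}))$ vanishes for some $g$. We fix such a $g$ and write $W=W_g$. The sphere $B$ has no Pontryagin classes, so a multiple of $\xi$ becomes null-bordant in $B\Diff_\partial(W_{g,1})$.

For $j=1,2$, choose a disc $K_j\subset S^4$ which contains $D_0\cup D_j$ in its interior and is disjoint from $D_{3-j}$. After passing to a multiple of $\xi$, we obtain a compact oriented manifold $B'$ with $\partial B'=B$ and smooth bundles
\[
\cX_j\to B',\qquad j=1,2,
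\]
with fiber $W$. The bundle $\cX_j$ restricts over $B$ to the fiberwise sum $E\#W$ at $q_j$, and it contains the product $(S^4\setminus K_j)\times B'$. Attaching $W\times\DD$ by the Alexander homeomorphism gives a topological bundle $\hat\cX_j$ over the closed manifold $\hat B=B'\cup-\DD$. The vertical tangent bundle of $\cX_j$ extends to a vector bundle over $\hat\cX_j$, again denoted by $V$.

Split the flat bundle of second cohomology groups of the fibers as $H^+_j\oplus H^-_j$, with positive and negative definite summands that are constant over $\DD$. We denote the half-spin bundles of $V$ by $S^\pm$ and set
\begin{equation}\label{eq:theta}
\cA=\hat A(V)\ch(S^+),\qquad \theta_j=\pi_*\cA-1-\ch(H^+_j)\in H^*(\hat B).
\end{equation}

\begin{lem}\label{lem:theta}
The class $\theta_j$ is homogeneous of degree $n+1$, and $\theta_j[\hat B]=C_k\,p_k(\xi)$, where $C_k\neq0$ depends only on $k$.
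\end{lem}

\begin{proof}
Let $\cL=\sum_i4^{1-i}L_i$, where the $L_i$ are Hirzebruch's polynomials. In terms of Chern roots, $\cL(V)=\prod x_i/\tanh(x_i/2)$, and so $2\cA=\cL(V)+e(V)$. The family signature theorem holds for topological bundles \cite{RW} and states that $\pi_*\cL(\tau)=\ch(H_j^+)-\ch(H_j^-)$. Flatness gives $\ch(H_j^+)+\ch(H_j^-)=2g$, while $\pi_*e(V)=2g+2$. Therefore
\[
2\theta_j=\pi_*\bigl(\cL(V)-\cL(\tau)\bigr).
\]
The bundles $V$ and $\tau$ agree outside the top-dimensional cell $\mathbf e$. Their Pontryagin classes thus agree below degree $4k$, and their $k$-th Pontryagin numbers differ by $\pm p_k(\xi)$. The coefficient of $p_k$ in $L_k$ is non-zero.
\end{proof}

In particular $\theta_1=\theta_2$, and we write $\theta$ for this class.

\subsection{The deformation operator}
Let $X$ be a closed, simply connected, oriented Riemannian four-manifold, and let $A$ be a unitary connection on a bundle $\cE$ of rank $r$ with $c_1=0$. We work with the adjoint of $d_A^*\oplus d_A^+$,
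\[
\cS_A:L^2_1\bigl((\Lambda^0\oplus\Lambda^+)\otimes\cE\bigr)\to L^2(\Lambda^1\otimes\cE),\qquad \cS_A(f,\omega)=d_Af+d_A^*\omega .
\]
Norms without a subscript are $L^2$ norms. We have
\begin{equation}\label{eq:Orth}
\|\cS_A(f,\omega)\|^2=\|d_Af\|^2+\|d_A^*\omega\|^2+2\operatorname{Re}\langle F_A^+f,\omega\rangle .
\end{equation}
The index of $\cS_A$ is $r(1+b^+)-2c_2(\cE)$. For a smooth bundle of such manifolds, with $V$ the vertical tangent bundle, the index theorem for families \cite{AS} reads
\begin{equation}\label{eq:AS}
\ch(\Ind\cS)=\pi_*\bigl(\cA\ch(\cE)\bigr).
\end{equation}
If $\cE$ is an $\SU(2)$ bundle, then $\ch(\cE)=\gamma(c_2(\cE))$, where
\[
\gamma(t)=2\cos\sqrt t=2-t+t^2/12-\cdots .
\]

A \emph{positive frame} on $X$ is a set of closed two-forms $\eta_i$ whose classes form a basis of a maximal positive subspace of $H^2(X;\RR)$. Put $\psi\omega=(\int\omega\wedge\eta_i)_i$. By Hodge theory, $\psi$ is injective on closed self-dual forms. There is thus a constant $C_0$ such that, for untwisted forms,
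\begin{equation}\label{eq:Background}
\|\omega\|_{L^4}\le C_0\bigl(\|d^*\omega\|+|\psi\omega|\bigr),\qquad \inf_{c\in\RR}\|f-c\|_{L^4}\le C_0\|df\| .
\end{equation}
We call $C_0$ a \emph{background constant} if it also bounds the volume of $X$.

\subsection{Two linear estimates}
Both estimates are variants of the excision argument in \cite[\S7.1]{DK}. They use the fact that, for $r_1\ll r_2$, there is a radial cut-off function $\chi$ which passes from $1$ to $0$ between the radii $r_1$ and $r_2$ and satisfies $\|d\chi\|_{L^4}\le C\log(r_2/r_1)^{-3/4}$.

Write $W$ minus a point as the union of a compact part $W^c$ and an end, and fix a metric for which the end is the exterior of the unit ball in $\RR^4$. Fix a positive frame supported in $W^c$. If $X$ is Euclidean near $q$, let $X\#_\eps W$ be obtained by replacing the ball $B(q,\eps)$ with $W^c$ scaled by $\eps$. We rescale the frame so that its $L^{4/3}$ norm is unchanged. A connection which is flat near $q$ extends over $W^c$ as a product, and the frame then defines a functional $\psi_W$ with values in $\RR^g\otimes\cE_q$.

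\begin{lem}[Adding a summand]\label{lem:Summand}
Let $\cT(\phi,v)=(\cS_A\phi+\sigma v,\ \ell(\phi,v))$, where $v$ and the values of $\ell$ lie in finite-dimensional spaces. Suppose that on a Euclidean ball $B(q,r)$ the connection is flat and $\sigma v=0$, and that $\ell$ does not depend on the values of $\phi$ in this ball. Assume that
\[
\|\phi\|_{L^4}+|v|\le C\|\cT(\phi,v)\|.
\]
If $\eps/r$ is smaller than a constant depending only on $C$, then $(\cT,\psi_W)$ on $X\#_\eps W$ satisfies the same estimate, with a constant depending only on $C$. It has the same index as $\cT$.
\end{lem}

\begin{proof}
We first show that compactly supported pairs $\phi=(f,\omega)$ on the punctured manifold $W$ satisfy the scale-invariant estimate
\begin{equation}\label{eq:AE}
\|\phi\|_{L^4}\le C_W\bigl(\|\cS\phi\|+|\psi_W\omega|\bigr)
\end{equation}
for the product connection. By \eqref{eq:Orth} we may treat $f$ and $\omega$ separately, and for $f$ this is the Sobolev inequality. The Weitzenb\"ock formula gives $\|\nabla\omega\|\le C'(\|d^*\omega\|+\|\omega\|_{L^2(W^c)})$. If \eqref{eq:AE} failed, Rellich's lemma would therefore produce a non-zero closed self-dual form $\omega\in L^4$ with $\psi_W\omega=0$. On the end its components are harmonic, so $\omega=|y|^{-2}\omega_0+O(|y|^{-3})$ with $\omega_0$ constant. Closedness forces $\omega_0=0$. Thus $\omega\in L^2$, and by conformal invariance it extends to a closed self-dual form on $W$. This contradicts the injectivity of $\psi_W$ on such forms.

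Now let $\chi$ equal one on the summand and be supported in $B(q,r)$. Apply \eqref{eq:AE} to $\chi\phi$ and the hypothesis to $((1-\chi)\phi,v)$. The commutator terms are bounded by a multiple of $\|d\chi\|_{L^4}\|\phi\|_{L^4}$ and can be absorbed. The last assertion follows from the index formula.
\end{proof}

Any connection can be \emph{flattened} near $q$ by cutting off its connection form, in radial gauge, on a ball of small radius. This changes the connection by an arbitrarily small amount in $L^4$, and so preserves estimates of the above kind. It has no effect on a connection which is already flat on the ball.

\begin{lem}[Concentrated connections]\label{lem:Bubble}
Given $C_0$, there are $\delta,C>0$ with the following properties. Let $X$ have background constant $C_0$, and let $A$ be a connection on a bundle of rank at most eight. Assume that
\begin{enumerate}
\item[(a)] $R$ is less than the injectivity radius at $x$, and on $B(x,R)$ we have $R^2|\mathrm{Rm}|<\delta$ and $\|\eta_i\|_{L^{4/3}}<\delta$;
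\item[(b)] $\|F_A^+\|<\delta$, and outside $B(x,\rho)$, where $\rho<\delta R$, there is a trivialization in which the connection form has $L^4$ norm less than $\delta$.
\end{enumerate}
Define $\psi$ by integrating over $X\setminus B(x,\rho)$ in this trivialization. Then
\begin{equation}\label{eq:H2}
\|\omega\|_{L^4}\le C\bigl(\|d_A^*\omega\|+|\psi\omega|\bigr).
\end{equation}
Suppose in addition that $A$ is an $\SU(2)$ connection with $c_2=1$ and that
\begin{enumerate}
\item[(c)] for some $\la\le\rho$ we have $\|F_A^+\|_{L^{4/3}}<\delta\la$, and on $B(x,\la)$ the connection is within $\delta$ in $L^4$ of the standard instanton of scale $\la$.
\end{enumerate}
Then $(\cS_A,\psi)$ is invertible, and $\|\phi\|_{L^4}\le C\la^{-1}\|(\cS_A,\psi)\phi\|$.
\end{lem}

\begin{proof}
Let $\chi$ equal one on $B(x,\rho)$ and be supported in $B(x,R)$. The Weitzenb\"ock formula on self-dual forms involves $\mathrm{Rm}$ and $F_A^+$, but not $F_A^-$. With the Kato and Sobolev inequalities it gives
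\[
\|\chi\omega\|_{L^4}^2\le C\|d_A^*(\chi\omega)\|^2+C\delta\|\chi\omega\|_{L^4}^2 .
\]
Applying \eqref{eq:Background} to the components of $(1-\chi)\omega$ gives
\[
\|(1-\chi)\omega\|_{L^4}\le C\bigl(\|d_A^*((1-\chi)\omega)\|+|\psi\omega|+\delta\|\omega\|_{L^4}\bigr).
\]
Adding these and absorbing the small terms proves \eqref{eq:H2}.

The standard instanton has no parallel section on $B(x,\la)$. By (c) and scale invariance, $\|f\|_{L^4(B(x,\la))}\le C\|d_Af\|$. By Kato's inequality and \eqref{eq:Background}, there is a constant $c$ with $\||f|-c\|_{L^4}\le C_0\|d_Af\|$. Comparing the two bounds on $B(x,\la)$ yields $\la|c|\le C\|d_Af\|$. Hence $\|f\|_{L^4}\le C\la^{-1}\|d_Af\|$ and
\[
\|F_A^+f\|_{L^{4/3}}\le|c|\,\|F_A^+\|_{L^{4/3}}+\|F_A^+\|\,\bigl\||f|-c\bigr\|_{L^4}\le C\delta\|d_Af\| .
\]
By \eqref{eq:H2}, the last term in \eqref{eq:Orth} is at most $C\delta\|d_Af\|(\|d_A^*\omega\|+|\psi\omega|)$ in absolute value. The required estimate follows for small $\delta$. Since $(\cS_A,\psi)$ has index zero, it is invertible.
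\end{proof}

\subsection{Small instantons and the collar}\label{subsec:Collar}
Let $X$ be spin. Away from the origin, the standard instanton of scale $\la$ on $T_xX$ is a connection on the product bundle with fiber $S^+_x$, with connection form $O(\la^2|y|^{-3})$. Cut off this form between the radii $\rho/2$ and $\rho$, transplant by the exponential map, and extend by the product connection. We denote the result by $A(x,\la,\rho)$. If $R$ satisfies (a) and $\la\le\rho/2\le R/2$, direct integration gives
\begin{equation}\label{eq:ModelError}
\la^{-1}\|F^+\|_{L^{4/3}}+\|F^+\|\le C\la/\rho .
\end{equation}
Thus Lemma \ref{lem:Bubble} applies whenever $\rho/R$ and $\la/\rho$ are less than a constant depending only on $C_0$. We then call $(\la,\rho)$ \emph{admissible} at $x$. Admissibility is an open condition, and it is preserved when $\rho$ and $\la/\rho$ decrease. Consequently, continuous admissible functions $(\la,\rho)$ extend from closed subsets of a compact parameter space.

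As $x$ ranges over the total space of a bundle of four-manifolds, these connections form a family on a bundle $\cE$ over the fiber square. It has
\begin{equation}\label{eq:c2Model}
c_2(\cE)=s+\Delta,\qquad s=c_2(S^+_x),
\end{equation}
where $\Delta$ is dual to the diagonal. Indeed, $\cE$ is identified with $S_x^+$ away from the diagonal and has $c_2=1$ on each fiber.

We use the collar theorem of Taubes and Donaldson in the following form. Its constants are uniform over a compact family of metrics, and the bound on $a$ follows from \cite[Theorem 7.2.24]{DK} with $p=8/3$.

\begin{thm}[Collar theorem]\label{thm:Collar}
\cite{Taubes}, \cite{Don}, \cite[\S\S7.2, 8.2]{DK}
Consider the moduli space of pairs $(b,[A])$, where $A$ is an anti-self-dual $\SU(2)$ connection with $c_2=1$ on the fiber $E_b$. Outside a compact set it is parametrized diffeomorphically by $E\times(0,\la_0)$, by a map of the form
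\[
(x,\la)\mapsto\bigl[A(x,\la,\sqrt\la)+a(x,\la)\bigr],\qquad\|a(x,\la)\|_{L^4}\le C\la^{3/4},
\]
with $a$ depending smoothly on $(x,\la)$.
\end{thm}

Write $A=A(x,\la,\sqrt\la)$. For $0\le t\le1$,
\[
F^+_{A+ta}=(1-t)F_A^++(t^2-t)(a\wedge a)^+ .
\]
By \eqref{eq:ModelError}, this is $O(\la^{3/2})$ in $L^{4/3}$ and $O(\la^{1/2})$ in $L^2$. Lemma \ref{lem:Bubble} shows that, for small $\la$,
\begin{equation}\label{eq:Homotopy}
\cS_{A+ta}\ \text{is invertible for all}\ x\in E\ \text{and}\ t\in[0,1].
\end{equation}

\section{$\SU(3)$ instantons and the sum rules}\label{sec:SumRules}

The following theorem plays the role that the superconformal simple type condition has in \cite{FL7}.

\begin{thm}[Sum rules]\label{thm:SumRules}
For each sufficiently small $\la$ there are a compact oriented $4k$-manifold $M$ with $\partial M=E$, a map $M\to B$ extending the projection, and an $\SU(2)$ bundle $\cE\to M\times_BE$ with a family of connections, with the following properties. The connection at $x\in\partial M$ is $A(x,\la,\sqrt\la)$. If $\cI\in K(M,\partial M)$ is the index class of $\cS$ and $u=c_2(\cE|_{q_1})\in H^4(M)$, then
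\begin{equation}\label{eq:SumRules}
\langle u^{k-1}c_2(\cI),[M]\rangle=0\qquad\text{and}\qquad\langle c_{2k}(\cI),[M]\rangle=0 .
\end{equation}
\end{thm}

The manifold $M$ is a perturbed and truncated $\SU(2)$ moduli space. We first describe the end of the $\SU(3)$ moduli space.

\begin{lem}\label{lem:End}
Outside a compact subset of the moduli space of $\SU(3)$ instantons with $c_2=1$ on the fibers of $E$, every instanton is regular and is the sum of a trivial connection and an $\SU(2)$ instanton in the collar.
\end{lem}

\begin{proof}
By Uhlenbeck's theorem \cite[\S4.4]{DK}, a divergent sequence has a subsequence which converges, away from one point, to a flat and hence trivial connection. Its terms eventually satisfy (a) and (b) of Lemma \ref{lem:Bubble}, both on the rank-three bundle and on the adjoint bundle. There is no functional $\psi$, because $b^+(S^4)=0$. So \eqref{eq:H2} shows that $d_A^*$ is injective on self-dual forms with values in either bundle.

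For the adjoint bundle, this is regularity. On the rank-three bundle, $\cS_A$ has index $3-2=1$, and so has a non-zero kernel. By \eqref{eq:Orth} this kernel consists of parallel sections. The orthogonal complement of a parallel section is an $\SU(2)$ instanton, which lies in the collar if we are far enough along the sequence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:SumRules}]
\emph{Step 1: The circle action.}
The stabilizer of an $\SU(3)$ connection with $c_2=1$ on $S^4$ is either the center $\ZZ/3$ or a circle $\operatorname{diag}(z,z,z^{-2})$. Any other reduction would force $c_2=0$. At a reducible connection, the Dirac operator has index $-1$ on the rank-two summand and index zero on the line. The stabilizer therefore acts on the determinant line of the Dirac operator by $z^{-1}$.

Let $\mathscr C$ be the space of gauge equivalence classes of triples consisting of a point $b\in B$, a connection on $E_b$, and a unit vector in this determinant line. The gauge group acts freely on triples, so $\mathscr C$ is a Hilbert manifold and carries a universal $\SU(3)$ bundle. Rotating the unit vector gives a circle action on $\mathscr C$. After dividing the circle by $\ZZ/3$, the action is free away from its fixed set. The fixed set consists of the reducible connections, and the normal weight is one.

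The map $A\mapsto F_A^+$ is an equivariant Fredholm section over $\mathscr C$. Its real determinant line is orientable, since $B$ is simply connected and the gauge group is connected, $\pi_4\SU(3)$ being zero. At a reducible solution the linearization has three parts:
\begin{itemize}
\item the linearization of the $\SU(2)$ equation, with the parameter $b$;
\item the operator $d^+$ on coclosed scalar one-forms, which is invertible;
\item the normal operator $\cS_A^*$ on the rank-two summand, which is invertible on the collar by \eqref{eq:Homotopy}.
\end{itemize}

\emph{Step 2: Thickening.}
By Lemma \ref{lem:End}, the section is transverse outside a compact subset of its zero set. We may therefore choose a trivial real representation $\Xi_0$, a complex representation $\Xi_1$ of weight one, and an equivariant bundle map $\varphi$ from $\Xi_0\oplus\Xi_1$ to the target bundle whose image spans the cokernels. We take $\varphi$ to vanish far out on the collar. Along the fixed set, we take $\varphi(\Xi_0)$ to lie in the $\mathfrak{su}(2)$ summand.

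Near the original zero set, the solutions of $F_A^+=\varphi(v_0,v_1)$ form an oriented finite-dimensional manifold with a circle action. Fix a small value of $v_0$ which is regular on this manifold and on its fixed set, and let $\mathscr U$ be the level set. The zero set of the equivariant map $v_1:\mathscr U\to\Xi_1$ is compact apart from the collar.

The fixed set $M^\circ\subset\mathscr U$ is a manifold of dimension $n+5=4k$ which parametrizes $\SU(2)$ connections. Its only end is the collar. Its normal bundle $\nu$ is complex, so $M^\circ$ is oriented. Far out on the collar, $\mathscr U=M^\circ\times\Xi_1$ and $v_1$ is the projection. We obtain $M$ by truncating $M^\circ$ at scale $\la$ and attaching the homotopy \eqref{eq:Homotopy}. We choose the overall orientation so that $\partial M=E$.

The element $-1\in\SU(2)$ acts non-trivially on the real determinant line of the Dirac operator, so there is a universal $\SU(2)$ bundle $\cE$ over $M^\circ\times_BE$. It agrees with the bundle of Section \ref{subsec:Collar} on the collar, because $E$ is simply connected. Along $M^\circ$, the universal $\SU(3)$ bundle is $\cE\otimes L\oplus L^{-2}$ for an equivariant line bundle $L$ on $M^\circ$. Its Dirac determinant is $L^{-1}$, up to a line bundle of order two. By the definition of $\mathscr C$, it follows that $\alpha=c_1(L)$ is a multiple of the generator $h$ of $H^2_{S^1}(\mathrm{pt})$. In particular $L$ has torsion first Chern class non-equivariantly.

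The map $dv_1:\nu\to\Xi_1$ is a finite-dimensional reduction of the normal operator, and it is an isomorphism over the end. Hence the relative class $\Xi_1-\nu$ has the same even rational Chern classes as $\cI$.

\emph{Step 3: The link bounds.}
Remove an invariant tubular neighborhood of $M^\circ$ from $\mathscr U$ and divide by the circle. The result is an oriented manifold with boundary $\PP(\nu)$. The map $v_1$ defines a section, with compact zero set, of the vector bundle associated with $\Xi_1$. On the boundary this section is homotopic to $dv_1$, through sections that are unchanged over the end. Let $\mathsf e\in H^*_c(\PP(\nu))$ be the Euler class of $\Xi_1\otimes\mathcal O(1)$, localized by $dv_1$. Stokes' theorem gives
\begin{equation}\label{eq:Stokes}
\langle z\smile\mathsf e,[\PP(\nu)]\rangle=0\qquad\text{for all }z\in H^{4k-2}_{S^1}(\mathscr U).
\end{equation}
The class $h$ restricts to the hyperplane class of $\PP(\nu)$. Since $\nu$ and $\Xi_1$ have equal ranks, the definition of Segre classes gives $\pi_*(h^j\mathsf e)=c_{j+1}(\Xi_1-\nu)$.

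The second Chern class of the universal $\SU(3)$ bundle at $q_1$ restricts to $u-3\alpha^2$ on $M^\circ$. Thus $u$ extends to an equivariant class $\hat u$ on $\mathscr U$. Taking $z=h\hat u^{k-1}$ and $z=h^{2k-1}$ in \eqref{eq:Stokes} yields \eqref{eq:SumRules}.
\end{proof}

We now put the sum rules in linear form. On $\partial M$ we have $u=s+\mathrm{PD}[q_1\times B]$ by \eqref{eq:c2Model}. This class vanishes, since $H^4(E)=H^4(S^4)$ and $c_2(S^+)[S^4]=-1$. Choose a lift $\tilde u\in H^4(M,\partial M)$ of $u$. As $k\ge2$, the number
\[
I=\langle\tilde u\,u^{k-1},[M]\rangle
\]
does not depend on the lift.

\begin{cor}\label{cor:Linear}
We have $I=0$ and $\langle\ch_{2k}(\cI),[M]\rangle=0$.
\end{cor}

\begin{proof}
Let $\mu$ be the generator of $H^4(S^4)$. On $M\times_BE\cong M\times S^4$ we have $\cA=2+\mu$ and $c_2(\cE)=u+\mu$. By \eqref{eq:AS}, the image of $\ch(\cI)$ in $H^*(M)$ is
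\begin{equation}\label{eq:Absolute}
\gamma(u)+2\gamma'(u)=-\tfrac23u+\cdots .
\end{equation}
So $c_2(\cI)$ has image $\frac23u$, and the first sum rule reads $\frac23I=0$.

In a product of relative classes, all factors but one may be replaced by their images in $H^*(M)$. By \eqref{eq:Absolute}, every product of two or more components of $\ch(\cI)$, of total degree $4k$, therefore evaluates to a multiple of $I$. Modulo such products $c_{2k}=-(2k-1)!\ch_{2k}$, and the second sum rule gives the remaining assertion.
\end{proof}

\section{Computing the relative Chern number}\label{sec:Chern}

This section uses only the boundary values of the family over $M$. Let $a_k$ be the coefficient of $u^k$ in \eqref{eq:Absolute}.

\begin{prop}\label{prop:Chern}
If $\la$ is sufficiently small, then
\[
\langle\ch_{2k}(\cI),[M]\rangle=a_kI-\theta[\hat B].
\]
\end{prop}

\subsection{Stabilizing a compact family}

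\begin{lem}\label{lem:Family}
Let $\cT=(\cS,\psi)$ be a family of index zero over a compact space $Q$, invertible over a closed subspace $Q'$. Suppose that the fibers contain a fixed Euclidean ball about $q$, disjoint from the forms defining $\psi$. Flatten the connections on a sufficiently small ball about $q$, and then add a sufficiently small summand $W$ there. The family $(\cT,\psi_W)$ is invertible over $Q'$ and has the same index class in $K(Q,Q')$ as $\cT$.
\end{lem}

\begin{proof}
Choose a family of maps $\sigma$ from $\CC^m$ to the target of $\cT$, vanishing over $Q'$, such that $\cT+\sigma$ is surjective. Let $\mathcal K$ be its kernel bundle, so that $\mathcal K=\CC^m$ over $Q'$. Let $\ell$ be the $L^2$ projection of $(\phi,v)$ onto $\mathcal K$. Then $(\cT+\sigma,\ell)$ is invertible, and $\ell(\phi,v)=v$ over $Q'$. Any invertible family of this shape identifies the index class with $\mathcal K-\CC^m$, trivialized by the identity over $Q'$.

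Invertibility persists when we flatten the connections and cut off $\sigma$ and $\ell$ on a small ball about $q$. By Lemma \ref{lem:Summand}, it persists when the summand is added. The resulting family has the same shape, with the same bundle $\mathcal K$.
\end{proof}

\subsection{A closed cycle of connections}
Fix $\eps_*$ less than half the radii of $D_1$ and $D_2$. Identify $\cX_j|_B$ with $E\#_{\eps_*}W$. Extend the metric over $B'$, keeping it unchanged outside $K_j$. Represent $H_j^+$ by closed forms supported in the part of the fiber which replaces $K_j$, extending the frame of $W$. Such representatives exist because the choices involved are contractible. Finally, attach a collar $B\times(0,\eps_*]$ to $B'$, with fiber $E_b\#_\eps W$ over $(b,\eps)$.

There is a single background constant $C_0$ for the following manifolds: the fibers of $E$, the fibers of the extended bundles $\cX_1$ and $\cX_2$, and the sums at $q_1$ of fibers of $\cX_2$ with all sufficiently small copies of $W$. To see this, apply Lemma \ref{lem:Summand} once or twice to the product connection, including in $\ell$ an average of $f$ over a region away from $D_1\cup D_2$, and use compactness for the remaining values of $\eps$. Admissibility will refer to this constant.

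We now make four choices, in order.

\emph{(1) The scale $\la$.} We take $\la$ so small that Theorem \ref{thm:SumRules} applies and $(\la,\sqrt\la)$ is admissible at the following points:
\begin{itemize}
\item all points of $E$;
\item the points of $D_1$ in the fibers of $\cX_2$;
\item the points outside the interior of $D_1$ in $E_b\#_\eps W$, with the sum taken at $q_1$, for every $\eps\le\eps_*$.
\end{itemize}
We call the connections $A(x,\la,\sqrt\la)$ \emph{coarse}.

\emph{(2) The first summand.} Flatten the connections over $M$ near $q_1$ and add a summand of size $\eps_1$ there, as in Lemma \ref{lem:Family}. Do the same for the coarse connections centered in $D_1$ on the fibers of $\cX_2$. For the latter, the bound $C\la^{-1}$ in Lemma \ref{lem:Bubble} is uniform in the fiber. By Lemma \ref{lem:Summand}, one choice of flattening radius and of $\eps_1$ keeps all of these operators invertible. We take the radius so small that flattening does not affect coarse connections centered outside the interior of $D_1$.

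\emph{(3) Fine scales.} Choose admissible scale functions on $D_1\#_{\eps_1}W$ which equal $(\la,\sqrt\la)$ on $\partial D_1$. We call the corresponding connections \emph{fine}. Let $Q_1$ be the total space of $\cX_1$ over $B'\cup(B\times[\eps_1,\eps_*])$. On $\partial Q_1=E\#_{\eps_1}W$, use the coarse scales outside $D_1$ and the fine scales inside. Extend them to admissible functions on $Q_1$. This gives a family of connections parametrized by $Q_1$, with invertible operators.

The boundary families of $Q_1$ and of $Q_0:=M$ coincide outside $D_1$. Over $D_1$ one is fine and the other is coarse. Let
\[
N=(D_1\#W)\cup_{\partial D_1}-D_1
\]
be the closed four-manifold which parametrizes the fine and coarse connections together. Then, as chains,
\begin{equation}\label{eq:Boundary}
\partial Q_1=\partial Q_0+N\times B .
\end{equation}

\emph{(4) The second summand.} Apply Lemma \ref{lem:Family} at $q_2$ to the compact family over $Q_0\cup Q_1$, with $Q'=Q_1\cup\partial Q_0$. This adds a summand of some size $\eps_2$. Put
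\[
Q_2=N\times\bigl(B'\cup(B\times[\eps_2,\eps_*])\bigr).
\]
The connections parametrized by $N$ are products outside a small neighborhood of $D_1$. They can therefore be placed on the fibers of $\cX_2\#_{\eps_1}W$, and this defines a family over $Q_2$. Its operators are invertible: on the coarse part by (2), and on the fine part by Lemma \ref{lem:Bubble}. Over $\partial Q_2=N\times B$ it agrees with the family already constructed.

Let $P=Q_0\cup Q_1\cup Q_2$. By \eqref{eq:Boundary}, it carries the cycle
\[
[P]=Q_1-Q_2-Q_0 .
\]
Over $P$ we have a smooth bundle with fiber $W\#W$, an $\SU(2)$ bundle $\cE$, and a family $(\cS,\psi)$ which is invertible outside the interior of $Q_0$. Its index class is the extension by zero of $\cI$.

The functional $\psi$ takes values in $H_1^+\otimes\cE_1\oplus H_2^+\otimes\cE_2$. Here $H_j^+$ is extended as a constant bundle outside $Q_j$. The rank-two bundle $\cE_j$ on $P$ consists of the parallel sections with which the $j$-th frame is paired. Explicitly:
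\begin{itemize}
\item $\cE_1=S_x^+$ on $Q_1$ and on the fine part of $Q_2$, and $\cE_1=\cE|_{q_1}$ elsewhere;
\item $\cE_2=S_x^+$ on $Q_2$, and $\cE_2=\cE|_{q_2}$ elsewhere.
\end{itemize}
Write $U=c_2(\cE)$ and $u_j=c_2(\cE_j)$, and set
\begin{equation}\label{eq:Psi}
\Psi=\pi_*\bigl(\cA\,\gamma(U)\bigr)-\ch(H_1^+)\gamma(u_1)-\ch(H_2^+)\gamma(u_2).
\end{equation}
The index theorem \eqref{eq:AS} gives
\begin{equation}\label{eq:PsiP}
\Psi[P]=-\langle\ch_{2k}(\cI),[M]\rangle .
\end{equation}

\subsection{Evaluation on the cycle}
What remains is a computation in cohomology, for which topological bundles suffice.

\begin{proof}[Proof of Proposition \ref{prop:Chern}]
Let $Y=(S^4\#W)\cup D_1$. This is the union of the three closed manifolds $S^4\#W$, $S^4$, and $N$. By the Alexander homeomorphism, the boundaries of the $Q_i$ form a copy of $Y\times B$. Attach $Y\times\DD$ to $P$, and extend the bundle of four-manifolds over it as a topological product. The vector bundle $V$, and with it $\cA$, extends as in Section \ref{subsec:Bundles}. The bundles $H_j^+$ extend as constant bundles.

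When the center $x$ lies outside the interior of $D_0$, the bundles $\cE$ and $\cE_j$ do not depend on $b$, and $\cE$ is a product over the part of the fiber occupied by $\xi$. So these bundles extend over all of $Y\times\DD$ except the interior of the cell $\mathbf e=D_0\times\DD$. That cell has dimension $4k\ge8$, and hence the degree-four classes $U$, $u_1$, $u_2$ extend uniquely over it. By this uniqueness, any identity among degree-four classes which holds away from $\mathbf e$ holds everywhere. Formula \eqref{eq:Psi} now defines $\Psi$ on the enlarged space, where
\[
[P]=[\hat Q_1]-[\hat Q_2]-[\hat Q_0],
\]
with
\[
\hat Q_1=\hat\cX_1,\qquad\hat Q_2=N\times\hat B,\qquad\hat Q_0=M\cup-(S^4\times\DD).
\]

We will remove summands from the fibers by the following rule. Let $\mathcal Y=\mathcal Y_0\#\mathcal N$ be a fiberwise connected sum along trivialized discs. Suppose that $U$ is pulled back by the collapsing map $\mathcal Y\to\mathcal Y_0$ and has the value $u_q$ at the point where the sum is taken. The class $\cA$ of $\mathcal Y$ differs from the pullback of that of $\mathcal Y_0$ by a class supported in the summand. The fiber integral of this difference is $\pi_*^{\mathcal N}\cA-\pi_*^{S^4}\cA=\pi_*^{\mathcal N}\cA-1$. Therefore
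\begin{equation}\label{eq:Remove}
\pi^{\mathcal Y}_*\bigl(\cA\gamma(U)\bigr)=\pi^{\mathcal Y_0}_*\bigl(\cA\gamma(U)\bigr)+\bigl(\pi_*^{\mathcal N}\cA-1\bigr)\gamma(u_q).
\end{equation}
For the product bundle with fiber $W$ we have $\pi_*\cA-1=g$. Removing such a summand, together with its term in \eqref{eq:Psi}, thus leaves $\Psi$ unchanged.

\emph{The cycle $\hat Q_0$.} Remove both summands. As in \eqref{eq:Absolute}, we find $\Psi=\gamma(u_1)+2\gamma'(u_1)$. The class $u_1$ equals $u$ on $M$ and vanishes on $S^4\times\DD$. Hence
\begin{equation}\label{eq:Q0}
\Psi[\hat Q_0]=a_kI .
\end{equation}

\emph{The cycle $\hat Q_1$.} Remove the second summand. By \eqref{eq:c2Model} we have $U=s+\Delta$ and $u_1=s$. Since $\Delta^2=e\Delta$, where $e=e(V)$,
\[
\gamma(U)=\gamma(s)+\Delta\,\frac{\gamma(s+e)-\gamma(s)}{e}.
\]
The quotient is understood as a formal power series. We have $s+e=c_2(S^-)$ and $\ch(S^+)-\ch(S^-)=e/\hat A(V)$, so the quotient equals $-1/\hat A(V)$. Multiplying by $\cA=\hat A(V)\gamma(s)$ and integrating over the fiber gives
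\[
\Psi=\gamma(s)\bigl(\pi_*\cA-1-\ch(H_1^+)\bigr)=\gamma(s)\,\theta .
\]
By Lemma \ref{lem:theta}, $\theta$ has top degree on $\hat B$. Therefore
\begin{equation}\label{eq:Q1}
\Psi[\hat Q_1]=-c_2(S^+)[W]\;\theta[\hat B].
\end{equation}

\emph{The cycle $\hat Q_2$.} The fibers are connected sums, along $\partial K_2$, of a fixed manifold with the fibers of $\hat\cX_2$. After removing the latter by \eqref{eq:Remove}, all that remains is pulled back from $N$. So $\Psi$ equals $\gamma(u_2)\,\theta$ plus a class pulled back from $N$, and the second term does not contribute in degree $4k$. By the definition of $N$,
\[
u_2[N]=c_2(S^+)[S^4\#W]-c_2(S^+)[S^4]=c_2(S^+)[W]+1 .
\]
Therefore
\begin{equation}\label{eq:Q2}
\Psi[\hat Q_2]=-\bigl(c_2(S^+)[W]+1\bigr)\,\theta[\hat B].
\end{equation}

Combining \eqref{eq:Q0}, \eqref{eq:Q1}, and \eqref{eq:Q2} gives $\Psi[P]=\theta[\hat B]-a_kI$. The proposition now follows from \eqref{eq:PsiP}.
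\end{proof}

\section{Proofs of main results}\label{sec:Proofs}

\begin{proof}[Proof of Theorem \ref{thm:Main}]
Replace $\xi$ by a non-zero multiple as in Section \ref{subsec:Bundles}. Choose $\la$ small enough for Proposition \ref{prop:Chern}, and let $M$ be given by Theorem \ref{thm:SumRules}. By Corollary \ref{cor:Linear}, both $I$ and $\langle\ch_{2k}(\cI),[M]\rangle$ vanish. Proposition \ref{prop:Chern} then gives $\theta[\hat B]=0$, and Lemma \ref{lem:theta} gives $p_k(\xi)=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:Morlet}]
By Theorem \ref{thm:Main}, it suffices to show that $p_2$ is non-zero on $\pi_8B\STop(4)$. We use two known results. First, the classes $e,p_1,p_2,\dots$ are algebraically independent in $H^*(B\STop(4);\QQ)$ \cite[Theorem 1.1]{GRWPont}. Second, the map $\Top(4)/\Or(4)\to\Top/\Or$ is $5$-connected \cite[Theorem 8.7A]{FQ}, so that $\pi_i(\Top(4)/\Or(4))$ is finite for $i\le4$.

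The second result implies that the homotopy fiber $F$ of
\[
(e,p_1):B\STop(4)_\QQ\to K(\QQ^2,4)
\]
is $5$-connected. The rational Hurewicz theorem gives $H^8(F)=\operatorname{Hom}(\pi_8F,\QQ)$. If $p_2$ vanished on $\pi_8B\STop(4)$, it would therefore restrict to zero on $F$. As $H^i(F)=0$ for $0<i\le5$, the Serre spectral sequence would then show that $p_2$ is a polynomial in $e$ and $p_1$. This contradicts the first result.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:Gromoll}]
Up to sign, the Gromoll map is the composite of the smoothing map with the stabilization $\pi_7(\Top(4)/\Or(4))\to\pi_7(\Top/\Or)=\Theta_7$ \cite{BL}. Let $\xi\in\pi_3B\Diff_\partial(D^4)$. The group $\pi_7B\Or(4)\cong(\ZZ/12)^2$ has exponent twelve, so the image of $12\xi$ lifts to $\pi_8B\Top(4)$. By Theorem \ref{thm:Main}, this lift has $p_2=0$. It therefore maps to a torsion element of $\pi_8B\Top\cong\ZZ\oplus\ZZ/4$ \cite{Wil,KS}. Hence the image of $48\xi$ in $\ZZ/28$ is zero.
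\end{proof}

\begin{rmk}
Theorem \ref{thm:Main} shows that the smoothing map fails to be rationally surjective in degree $4k-5$ for every $k$ such that $p_k$ is non-zero on $\pi_{4k}B\Top(4)$. For that question when $k>2$, see Krannich and Kupers \cite{KK}. Our method is rational and concerns only surjectivity. It does not decide whether the smoothing map is injective, nor whether the image in Corollary \ref{cor:Gromoll} is zero.
\end{rmk}

\end{document}
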